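\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{subsection}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{hyp}[equation]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\F}{\mathbf F}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bD}{\mathbf D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fS}{\mathfrak S}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\Zpbar}{\overline{\Z}_p}
\newcommand{\rhobar}{\overline{\rho}}
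\newcommand{\rbar}{\overline{r}}
\newcommand{\Rbar}{\overline{R}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\BdR}{B_{\mathrm{dR}}^+}
\newcommand{\Gder}{G^{\mathrm{der}}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ad}{ad}

\title[Prescribed lifts for reductive groups]{Prescribed lifts of Galois representations valued in reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a reductive group, let $F$ be a number field, and let $\rhobar:\Gal_F\to G(\overline{\F}_p)$ have large image, with $p$ above an explicit bound. If $F$ is totally real and $\rhobar$ is odd, we construct lifts of $\rhobar$ on any prescribed components of the local deformation rings, with any regular Hodge--Tate weights and no auxiliary ramification. In all other cases we show that this local-to-global principle fails. For such $\rhobar$, this confirms an expectation of Emerton, Gee, Pan and Zhu.
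\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\refstepcounter{subsection}

Fix an odd prime $p$, a number field $F$, and a finite set $\Sigma$ of finite places of $F$ which includes those above $p$. Let $\cO$ be the ring of integers of a finite extension $E/\Q_p$, with uniformizer $\varpi$ and residue field $\F$.

Let $G$ be a smooth affine group scheme over $\cO$ with split reductive identity component $G^\circ$ and finite constant component group. Write $\Gder$ for the derived group of $G^\circ$. We assume that $\Gder\neq1$ and that $G/\Gder$ is commutative. This allows every connected group other than a torus, as well as the extension of a semisimple group by an outer involution. Let
\[
 \rhobar:\Gal_{F,\Sigma}\to G(\F)
\]
be a continuous homomorphism which surjects onto $G/G^\circ$.

A \emph{global deformation problem} $\cS$ specifies a lift $\psi$ of $\rhobar$ modulo $\Gder$ and, at each $v\in\Sigma$, a non-empty union of components of a local deformation ring, potentially semistable if $v|p$ (Definition~\ref{defn:problem}). We ask whether $\rhobar$ has a characteristic zero lift which satisfies these conditions and is unramified outside $\Sigma$.

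Emerton, Gee, Pan and Zhu~\cite{EGPZ} proved that it does when $G=\GL_2$, $F$ is totally real, $\rhobar$ is odd and the weights are regular, under Taylor--Wiles hypotheses. For general $G$ and $F$, and irreducible $\rhobar$, they expect such a theorem to hold exactly when the Galois-cohomological lower bound for the dimension of the global deformation ring $R_{\cS}$ is positive \cite[\S1]{EGPZ}. That bound is $1-\delta(\cS)$, where $\delta(\cS)\ge0$ is the \emph{defect} defined in~\eqref{eq:defect}. The defect vanishes if and only if $F$ is totally real, $\rhobar$ is odd, and the Hodge types are regular.

We prove both directions of this expectation for representations with large image. Let $\fg=\bigoplus_i\fg_i$ be the Lie algebra of $\Gder_{\F}$, decomposed according to the almost simple factors. Let $F_1/F$ be the extension cut out by $\rhobar$ modulo $G^\circ$, and let $F_0$ be the maximal totally real subfield of $F$.

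\begin{hyp}\label{hyp}
We have $p>2([F_1:F_0]\dim\fg+1)$ and $F_1\cap F_0(\zeta_p)=F_0$, and each $\fg_i$ is an absolutely irreducible representation of $\Gal_{F_1(\zeta_p)}$.
\end{hyp}

For example, if $G$ is connected and $F$ is totally real, it is enough that $p>2(\dim\fg+1)$ and that the image of $\rhobar$ contains the image of the $\F_p$-points of the simply connected cover of $\Gder$.

\begin{thm}[Theorem~\ref{thm:main}]\label{thm:intro}
Assume Hypothesis~\ref{hyp}. For every global deformation problem $\cS$, the ring $R_{\cS}$ is a finite $\cO$-algebra. If $\delta(\cS)=0$, it has positive $\cO$-rank, so that the set of lifts of $\rhobar$ of type $\cS$ is finite and non-empty.
\end{thm}

Thus if $F$ is totally real and $p\ge499$, an odd surjection $\Gal_{F,\Sigma}\to E_8(\F_p)$ has a lift which is unramified outside $\Sigma$ and crystalline of given regular weights as soon as it has crystalline lifts of these weights locally at the places above $p$. More generally, the theorem gives Galois-theoretic level lowering, level raising and change of weight in every Dynkin type.

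\begin{thm}[Theorem~\ref{thm:defect}]\label{thm:intro-defect}
Assume Hypothesis~\ref{hyp}, and suppose that $\rhobar(\Gal_{F_1(\zeta_p)})$ contains a regular semisimple element. For a global deformation problem $\cS$, the following are equivalent.
\begin{enumerate}
\item $\delta(\cS)=0$.
\item There is a lift of type $\cS'$ for every problem $\cS'$ obtained from $\cS$ by enlarging $E$ and adding finitely many places, with prescribed components, to $\Sigma$.
\end{enumerate}
More precisely, at suitable sets of Taylor--Wiles places of level $p^N$, the proportion of inertial types which are realised by a lift is $O(p^{-\delta(\cS)N})$.
\end{thm}

As in the method of Khare--Wintenberger~\cite{KW}, the existence of lifts follows from the finiteness of $R_{\cS}$ together with a lower bound for its dimension, which is due in this generality to Bellovin--Gee~\cite{BG}. One would like to obtain finiteness by mapping $G$ to $\GL_n$ and applying the automorphy lifting theorems of~\cite{BLGGT}. There are two obstacles. The resulting Hodge--Tate weights are usually not distinct; for $E_8$ they never are. Moreover, those theorems apply only to potentially diagonalizable components.

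Finiteness is, however, a question in characteristic $p$: we must show that $\rhobar$ has no non-constant deformation of type $\cS$ over $\F[[t]]$. We are therefore free to lift the local restrictions of such a deformation to characteristic zero in a new way, forgetting both the group $G$ and the original weights. Our main local result says that this can always be done so as to remove both obstacles.

\begin{thm}[Theorem~\ref{thm:local}]\label{thm:intro-local}
Let $K/\Q_p$ be finite, and let $r:\Gal_K\to\GL_n(\F[[t]])$ be a point of a potentially semistable lifting ring, of any Hodge type. After finite extensions of $K$ and $E$, the point $r$ lies on a component of a crystalline lifting ring with distinct labelled Hodge--Tate weights which contains a direct sum of characters.
\end{thm}

To prove this, we factor the Frobenius matrix of $r$ into elementary pieces and lift them one at a time. This gives an irreducible family of Breuil--Kisin modules of regular type, one member of which is diagonal. The family has no reason to be crystalline: that would require a certain period matrix to be Galois invariant modulo a power of the maximal ideal of $\BdR$. But $\Qpbar$ is dense in $\BdR$, by a theorem of Colmez. We show that the period matrix can be moved to a nearby algebraic one by a perturbation of the Frobenius over $\Ainf$ which is trivial modulo $p$. The perturbed family is then crystalline over a finite extension of $K$.

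\begin{remark}
Proving finiteness by comparing special fibres of local deformation rings is the strategy of~\cite{EGPZ}, and earlier of Allen--Calegari~\cite{AC} and Hu--Pa\v{s}k\=unas~\cite{HP}. Passing to an auxiliary self-dual representation in order to prove finiteness is also an idea of~\cite{AC}. In~\cite{EGPZ} the comparison is with weight two. The authors point out that their argument should extend to unitary groups of rank $n$ given potential diagonalizability in weights $0,\dots,n-1$, which is known for $n=2$, and for $n=3$ and $p\geq5$ by~\cite{BLL}. Theorem~\ref{thm:intro-local} is a substitute for this in every rank; see Remark~\ref{rem:unitary}.
\end{remark}

\begin{remark}
For unitary groups, lifts on prescribed components were constructed in~\cite{BLGGT} for potentially diagonalizable components, and in~\cite{CEG}, in rank two or odd rank, for components already known to occur globally. The Khare--Wintenberger method was applied to $E_6$ in~\cite{E6}, using a minuscule representation.

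For general $G$, Fakhruddin--Khare--Patrikis~\cite{FKP} construct geometric lifts by extending the method of Ramakrishna. Their irreducibility hypothesis is weaker than ours, but they must allow ramification at an auxiliary set of places. Theorem~\ref{thm:intro} removes this set.
\end{remark}

\begin{remark}
We do not treat small primes, or irreducible $\rhobar$ for which some $\fg_i$ is reducible, because the finiteness theorem of~\cite{BLGGT} requires residual irreducibility. In particular, for $\GL_2$ we do not recover the cases of~\cite{EGPZ} in which $p\le7$ or $\rhobar$ is dihedral. We also do not prove that our lifts are automorphic or pure.
\end{remark}

\section{Deformation rings}

\subsection{Definitions}
We enlarge $E$ freely, and in particular take all irreducible components to be geometrically irreducible. In this section we assume Hypothesis~\ref{hyp}. The bound on $p$ ensures that the Killing form of each $\fg_i$ is non-degenerate, so $\fg\cong\fg^*$. Irreducibility gives
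\begin{equation}\label{eq:H0}
 H^0(\Gal_F,\fg)=H^0(\Gal_F,\fg(1))=0.
\end{equation}

Fix a lift $\psi:\Gal_{F,\Sigma}\to(G/\Gder)(\cO)$ of $\rhobar$ modulo $\Gder$. All $G$-valued liftings, local or global, are required to induce $\psi$. Let $R_v^\psi$ be the universal lifting ring of $\rhobar|_{\Gal_{F_v}}$. For $v|p$, an inertial type $\tau_v$ and a $p$-adic Hodge type $\lambda_v$ determine a reduced $\cO$-flat potentially semistable quotient $R_v^{\tau_v,\lambda_v,\psi}$; see \cite{Kis08,BG}.

Let $d$ be the dimension of the flag variety of $G^\circ$. Let $d_v\le[F_v:\Q_p]d$ be the dimension of the variety of Hodge filtrations of type $\lambda_v$. The type $\lambda_v$ is \emph{regular} if equality holds.

\begin{defn}\label{defn:problem}
A \emph{global deformation problem} is a tuple $\cS=(\psi,\Sigma,\{\Rbar_v\}_{v\in\Sigma})$, in which $\Rbar_v$ is the reduced $\cO$-flat quotient of $R_v^\psi$ given by a non-empty union of irreducible components
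\begin{itemize}
\item of $R_v^\psi[1/p]$, if $v\nmid p$;
\item of some $R_v^{\tau_v,\lambda_v,\psi}[1/p]$, if $v|p$. We do not require $\lambda_v$ to be regular.
\end{itemize}
A lifting of $\rhobar$ to a representation of $\Gal_{F,\Sigma}$ is \emph{of type $\cS$} if its restriction to $\Gal_{F_v}$ factors through $\Rbar_v$ for each $v\in\Sigma$.
\end{defn}

Deformations are liftings up to conjugation by elements of $\Gder$ which reduce to the identity. By~\eqref{eq:H0}, the deformations of type $\cS$ are represented by a complete local Noetherian $\cO$-algebra $R_{\cS}$. By a \emph{lift of type $\cS$} we mean a $\Zpbar$-point of $R_{\cS}$. We set
\begin{equation}\label{eq:defect}
 \delta(\cS)=\sum_{v|\infty}\dim\fg^{\Gal_{F_v}}-\sum_{v|p}d_v .
\end{equation}
A complex place contributes $\dim\fg>2d$ to the first sum. A real place contributes at least $d$, and $\rhobar$ is \emph{odd} if every real place contributes exactly $d$. So $\delta(\cS)\ge0$, with equality precisely in the case described in the introduction.

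By \cite[Thm.~A]{BG}, the ring $\Rbar_v$ has dimension $1+\dim\fg$ if $v\nmid p$, and $1+\dim\fg+d_v$ if $v|p$. Hence $R^{\loc}_{\cS}=\widehat\bigotimes_{v\in\Sigma}\Rbar_v$ is $\cO$-flat, and
\begin{equation}\label{eq:dimloc}
 \dim R^{\loc}_{\cS}=1+|\Sigma|\dim\fg+\sum_{v|p}d_v .
\end{equation}

\begin{prop}\label{prop:lower}
If $\delta(\cS)=0$, then $\dim R_{\cS}\ge1$.
\end{prop}
\begin{proof}
Given~\eqref{eq:H0}, this is \cite[Thm.~B]{BG}. That theorem is stated for the full local rings of given types. Its proof presents the framed global ring over the local rings and uses only their dimensions, so it applies equally to unions of components.
\end{proof}

\section{The special fibres of potentially semistable deformation rings}

\subsection{Representations over \texorpdfstring{$\F[[t]]$}{F[[t]]}}
Let $K/\Q_p$ be a finite extension with residue field $k$, and let $C$ be the completion of $\overline K$. Choose a uniformizer $\pi$ and a compatible system $\pi^\flat\in\cO_{C^\flat}$ of $p$-power roots of $\pi$. Let $K_\infty/K$ be the extension that they generate.

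\begin{defn}\label{defn:pst}
A representation $r:\Gal_K\to\GL_n(\F[[t]])$ is \emph{semistable} if it is obtained by a local $\cO$-algebra map $R\to\F[[t]]$ from a representation $r_R:\Gal_K\to\GL_n(R)$ of the following kind: $R$ is an $\cO$-flat complete local Noetherian $\cO$-algebra, and the $\Qpbar$-points of $r_R$ are semistable with Hodge--Tate weights in a fixed finite interval. We say that $r$ is \emph{potentially semistable} if its restriction to some open subgroup is semistable.
\end{defn}

We can always take $R$ to be reduced. These conditions are preserved by restriction and by enlarging $E$. They are also preserved by direct sums, as one sees by taking completed tensor products of the rings $R$.

Call an irreducible component of a crystalline lifting ring \emph{diagonal} if its Hodge--Tate weights are distinct at every embedding, and one of its $\Qpbar$-points is a direct sum of characters. Restriction to an open subgroup maps a diagonal component into a diagonal component.

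\begin{thm}\label{thm:local}
Let $r:\Gal_K\to\GL_n(\F[[t]])$ be potentially semistable. After enlarging $E$, there is a finite extension $K'/K$ such that $r|_{\Gal_{K'}}$ factors through a diagonal component of a crystalline lifting ring of $\rbar|_{\Gal_{K'}}$.
\end{thm}

The proof occupies the rest of this section. The assertion concerns only the prime ideal of the lifting ring defined by $r$. So we may replace $\F[[t]]$ by its integral closure in a finite extension of $\F((t))$, which we again write as $\F[[t]]$. We may also assume that $r$ is semistable, that $\rbar$ is trivial, that $\zeta_p\in K$, and that $k$ embeds in $\F$.

From now on $\varphi$ acts trivially on coefficient rings such as $\F[[t]]$, by Frobenius on $k$, $C^\flat$ and their Witt vectors, and by $u\mapsto u^p$ on a variable $u$. In characteristic $p$ we identify $u$ with $\pi^\flat$.

\begin{lem}\label{lem:B}
\begin{enumerate}
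\item Any semistable representation over $\F[[t]]$ is trivial on an upper ramification group $\Gal_K^{\nu}$.
\item After a finite extension of $\F[[t]]$, there is a matrix
\[
 B\in\GL_n\bigl((k\otimes_{\F_p}\F)[[t,u]][1/u]\bigr),\qquad B\equiv1\bmod t,
\]
such that $r|_{\Gal_{K_\infty}}$ is isomorphic to the module of solutions of $B\varphi(x)=x$ in $(C^\flat\otimes_{\F_p}\F)[[t]]^n$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Take $R$ to be reduced, so that the kernels of its $\Qpbar$-points have intersection zero. By Chevalley's lemma, some finite intersection of these kernels is contained in the kernel of $R\to\F[t]/t^i$. Thus $r\bmod t^i$ is killed by $p$, and is a quotient of a lattice in a semistable representation whose weights are bounded independently of $i$. The main theorem of~\cite{CL} gives a bound $\nu$ which depends only on $K$ and the range of weights.

(2) Twisting $r_R$ by a power of the cyclotomic character does not change $r$, so we may assume that its weights are effective. By \cite[1.3, 1.5.1, 1.6.4]{Kis08}, the Breuil--Kisin lattices of height at most a given bound in the \'etale $\varphi$-module of $r_R$ are parametrised by a projective $R$-scheme. For a large enough bound, its image contains all $\Qpbar$-points of $R$, since these are semistable. It therefore surjects onto $\Spec R$.

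By the valuative criterion, $R\to\F[[t]]$ lifts to this scheme after a finite extension. The resulting lattices modulo the powers of $t$ have as their limit a free $(k\otimes\F)[[t,u]]$-module, whose Frobenius matrix is invertible after inverting $u$. Dualising to pass to the covariant functor gives a matrix $B$ describing $r|_{\Gal_{K_\infty}}$. As $\rbar$ is trivial, a change of basis in $\GL_n((k\otimes\F)((u)))$ makes $B\equiv1\bmod t$.
\end{proof}

\subsection{Lifting the Frobenius matrix}
Put $A=\cO\langle s\rangle[[t]]$, a domain, and let $\fa=(\varpi,t)\subset A$. We call the specialisation $s=t=0$ the \emph{origin}. Let $\fS=(W(k)\otimes_{\Z_p}A)[[u]]$, and let $f\in W(k)[u]$ be the Eisenstein polynomial of $\pi$, of degree $e$.

For $E$ large, $\fS$ is a product of copies of $A[[u]]$ indexed by the embeddings $\tau:W(k)\to\cO$. In the factor indexed by $\tau$ we have $f=\prod_{j=1}^e(u-\pi_{\tau,j})$, with the $\pi_{\tau,j}\in\varpi\cO$ distinct. The $f$-adic completion of $\fS[1/p]$ is thus
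\[
 \widehat{\fS}=\prod_{\tau,j}A[1/p][[u-\pi_{\tau,j}]].
\]
For $\mu\in\Z^n$ write $x^\mu=\operatorname{diag}(x^{\mu_1},\dots,x^{\mu_n})$. Call $\mu$ \emph{regular} if its entries are distinct.

\begin{prop}\label{prop:Phi}
After replacing $K$ and $\pi$ by $K(\pi^{1/p^a})$ and $\pi^{1/p^a}$ for some $a$, there is a matrix $\Phi\in\GL_n(\fS[1/f])$ with the following properties.
\begin{enumerate}
\item $\Phi\equiv1\bmod\fa$, and $\Phi\equiv B\bmod(\varpi,s-1)$.
\item $\Phi=X_1\Delta X_2$, where $X_1,X_2\in\GL_n(\widehat{\fS})$, and $\Delta$ is equal to $f^{\mu_{\tau,j}}$ in the factor indexed by $(\tau,j)$, with each $\mu_{\tau,j}$ regular.
\item $\Phi$ and $X_2$ are diagonal at the origin.
\end{enumerate}
\end{prop}
\begin{proof}
We work in one factor $\tau$ at a time. Put $\Lambda=\F[[t,u]]$.

We claim that $\GL_n(\Lambda[1/u])$ is generated by $\GL_n(\Lambda)$ and the $u^\mu$ with $\mu$ regular. The subgroup that they generate contains $\operatorname{diag}(u,1,\dots,1)$, because $(1,0,\dots,0)$ is a difference of two regular vectors. So it contains the scalar $u$, and it suffices to treat a matrix $Y\in M_n(\Lambda)$ whose determinant is $u^j$ times a unit. If $j>0$, then $Y\bmod u$ is a singular matrix over $\F[[t]]$. After multiplying $Y$ on the left by an element of $\GL_n(\F[[t]])$, we can therefore divide its first row by $u$. The claim follows by induction on $j$.

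Write $B=g_0u^{\mu_1}g_1\cdots u^{\mu_l}g_l$, with $g_j\in\GL_n(\Lambda)$ and $\mu_j$ regular. Over the local ring $\F[[u]]$, the matrix $\overline g_j=g_j|_{t=0}$ is the product of a diagonal matrix and elementary matrices. Multiplying the off-diagonal entries of the latter by $s$ gives $h_j(s)\in\GL_n(\F[[u]][s])$, with $h_j(1)=\overline g_j$ and $h_j(0)$ diagonal.

Let $w(t,s)$ be the product obtained from our expression for $B$ by replacing each $g_j$ with $g_j\overline g_j^{\,-1}h_j(s)$. Then $w(t,s)w(0,s)^{-1}$ equals $1$ at $t=0$, and equals $B$ at $s=1$. It is a word in matrices $u^\mu$ with $\mu$ regular, and matrices in $\GL_n((A/\varpi)[[u]])$ which are diagonal at the origin.

Replacing $\pi$ by $\pi^{1/p^a}$ leaves $K_\infty$ unchanged, substitutes $u^{p^a}$ for $u$, and multiplies $e$ by $p^a$. We can thus assume that, for every $\tau$, the word has at most $e-2$ letters of the form $u^\mu$. Appending a trivial word $u^\mu\cdots u^\mu u^{-c\mu}$ with $c\geq1$, we arrange that it has exactly $e$ of them. Write the word as $g'_0u^{\mu_{\tau,1}}g'_1\cdots u^{\mu_{\tau,e}}g'_e$. Lift each $g'_j$ to a matrix $\widetilde g_j\in\GL_n(A[[u]])$ which is diagonal at the origin, and set
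\[
 \Phi=\widetilde g_0\,(u-\pi_{\tau,1})^{\mu_{\tau,1}}\,\widetilde g_1\cdots(u-\pi_{\tau,e})^{\mu_{\tau,e}}\,\widetilde g_e .
\]
Then (1) holds. In the factor $(\tau,j)$ of $\widehat{\fS}$, every letter other than $(u-\pi_{\tau,j})^{\mu_{\tau,j}}$ is invertible, and $f/(u-\pi_{\tau,j})$ is a unit. Taking $X_2$ to be the product of the letters to the right of this one gives (2) and (3).
\end{proof}

Fix an integer $h\ge1$ which bounds the absolute values of the entries of all the $\mu_{\tau,j}$. By construction, $\Phi^{\pm1}\in f^{-h}M_n(\fS)$.

\subsection{Period rings with coefficients}
Let $\Ainf=W(\cO_{C^\flat})$ and $\xi=p-[p^\flat]$. Normalise the valuation $v^\flat$ of $C^\flat$ by $v^\flat(p^\flat)=1$. For $q\in\{1,p,p^2,\dots\}$ we have the Gauss valuation
\[
 v_q\Bigl(\sum_ip^i[x_i]\Bigr)=\inf_i\bigl(v^\flat(x_i)+iq\bigr)
\]
on $\Ainf[1/p]$; see \cite[\S1.4]{FF}. The completion for $v_1$ is the ring $B^+_{\max}$ of \cite[\S III.2]{Col98}.

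Give $A$ its $p$-adic topology, and choose an orthonormal $\Z_p$-basis of it. Extend $v_q$ to $A\otimes_{\Z_p}\Ainf[1/p]$, and then to matrices, by taking the infimum over coordinates. Let $\bB_q$ be the completion. We have $v_q(xy)\ge v_q(x)+v_q(y)$, with equality if $x\in\Ainf[1/p]$. In particular $v_q$ extends to $\bB_q[1/\xi]$, and $v_q(\xi)=1$.

Let $\bA$ be the $(p,[p^\flat])$-adic completion of $A\otimes_{\Z_p}\Ainf$. It is closed in $\bB_1$. We map $\fS$ to $\bA$ by $u\mapsto[\pi^\flat]$, so that $f$ becomes a unit multiple of $\xi$. The group $\Gal_K$ acts $A$-linearly, continuously and isometrically on all these rings. Put
\[
 \bC_N=(\bA/\xi^N)[1/p],\qquad \bC=\varprojlim_N\bC_N .
\]
For $y\in\bC_N$, let $v(y)$ be the supremum of the integers $a$ with $y\in p^a(\bA/\xi^N)$. We use the following facts.

\begin{enumerate}
\item[(P1)] We have $v_q\ge v_1$ on $\bA$. There are maps $\bB_q\to\bB_1$ with $v_1\ge v_q/q$, and $\varphi:\bB_q\to\bB_{pq}$ satisfies $v_{pq}(\varphi x)=p\,v_q(x)$. In particular $\varphi$ acts on $\bB_1$, with $v_1(\varphi x)\ge v_1(x)$.
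\item[(P2)] We have $\bB_q/\xi^N=\bC_N$. If $x\in\bB_1$, its image in $\bC_N$ satisfies $v(x)\ge v_1(x)-N$.
\item[(P3)] If $x\in\bB_1$ is the image of an element of the unit ball of $\bB_q$ for every $q$, then $x\in\bA$.
\end{enumerate}
Indeed, (P1) is immediate from the definitions. The unit ball of $\bB_q$ consists of the series $\sum_{i\ge0}a_i([p^\flat]^q/p)^i$ with $a_i\in\bA$ tending to zero. As $[p^\flat]^q/p-p^{q-1}\in(\xi/p)\Ainf$, such a series converges in $p^{1-N}(\bA/\xi^N)$, and is congruent modulo $\xi\bB_q$ to an element of $\bA$. This gives (P2), by induction on $N$. The series differs from $a_0$ by an element with $v_1\ge q-1$, which gives (P3).

Put $\omega=[p^\flat]/p=1-\xi/p$. Then $v_1(\omega)=0$ and $\varphi(\omega)=p^{p-1}\omega^p$. Hence $\varphi(\xi)$ is a unit of $\bB_1$, and
\[
 \Psi=\varphi(\Phi)\in\GL_n(\bB_1).
\]
Let $b\in\GL_n((W(k)\otimes A)[1/p])$ be the value of $\Psi$ at $u=0$. It is fixed by $\Gal_K$.

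We now apply Dwork's trick. Since $\Psi-b\in uM_n(\bB_1)$, the successive differences of the matrices
\[
 P_j=\Psi\varphi(\Psi)\cdots\varphi^j(\Psi)\,\varphi^j(b)^{-1}\cdots\varphi(b)^{-1}b^{-1},
\]
and those of their inverses, satisfy $v_1\ge p^j/e-O(j)$. So the $P_j$ converge to a matrix $P\in\GL_n(\bB_1)$, which is diagonal at the origin and satisfies
\begin{equation}\label{eq:P}
 \Psi\varphi(P)=Pb .
\end{equation}

\subsection{Making the periods algebraic}
The next lemma says that any sufficiently small change in the periods modulo $\xi^N$ is produced by a change in $\Phi$ which is trivial modulo $p$.

\begin{lem}\label{lem:perturb}
Let $N\ge1$. If $T\in\GL_n(\bC_N)$ is sufficiently close to $1$, there are $X\in pM_n(\bA)$ and $P'\in\GL_n(\bB_1)$ such that, with $\Phi'=\Phi(1+X)$, we have
\[
 \varphi(\Phi')\varphi(P')=P'b,\qquad (1+X)P'\equiv TP\bmod\xi^N .
\]
If $T$ is diagonal at the origin, then so are $X$ and $P'$.
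\end{lem}
\begin{proof}
The ring $\Ainf/\xi^N$ is $p$-adically complete and $p$-torsion free, so the quotient map from $\Ainf$ has a $\Z_p$-linear section. Extending scalars gives a continuous $A$-linear section $\sigma:\bC_N\to\bA[1/p]$ which takes $\bA/\xi^N$ into $\bA$. The image of $\omega$ in $\bC_N$ is a unit, and the binomial expansion gives $v(\omega^{-L})\ge-N$ for all $L\geq1$. Thus $\sigma_L(y)=\omega^L\sigma(\omega^{-L}y)$ is another section, and
\begin{equation}\label{eq:section}
 \sigma_L(y)\in p^{v(y)-N}\omega^L\bA .
\end{equation}
The important point is that the loss $N$ does not depend on $L$.

For $Z\in\omega^LM_n(\bB_1)$, put $Y(Z)=\Psi\varphi(Z)\Psi^{-1}$. This is additive in $Z$ and lies in $\omega^LM_n(\bB_1)$. As $\varphi(\omega^L)=p^{(p-1)L}\omega^{pL}$, we may fix $L$ so large that
\begin{equation}\label{eq:gain}
 v_1(Y(Z))\ge v_1(Z)+2N+1
\end{equation}
for all such $Z$. Suppose that $v(T-1)\ge L+N+1$. On the complete metric space
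\[
 \mathcal Z=\{Z\in\omega^LM_n(\bB_1):v_1(Z)\ge L+1\},
\]
define
\[
 X(Z)=\sigma_L\bigl(T(1+Y(Z))^{-1}-1\bigr).
\]
By (P2), \eqref{eq:section} and~\eqref{eq:gain}, we have
\[
 X(Z)\in p^{L+1}\omega^LM_n(\bA)\subset\mathcal Z\cap pM_n(\bA),
\]
and $v_1(X(Z)-X(Z'))\ge v_1(Z-Z')+1$. It follows that
\[
 Z\mapsto(1+X(Z))(1+Y(Z))-1
\]
is a contraction of $\mathcal Z$.

Let $Z$ be its fixed point, and put $X=X(Z)$ and $P'=(1+Y(Z))P$. The required congruence holds by the definition of $X$. By~\eqref{eq:P},
\[
 \varphi(\Phi')\varphi(P')=\Psi\varphi(1+Z)\varphi(P)=(1+Y(Z))\Psi\varphi(P)=P'b .
\]
If $T$ is diagonal at the origin, then so is every iterate of the contraction starting from $0$. This proves the last assertion.
\end{proof}

Take $N=2h$. By Colmez's theorem~\cite{Col12}, $\Qpbar$ is dense in $\BdR/\xi^N$, and so $A\otimes_{\Z_p}\Qpbar$ is dense in $\bC_N$. We can therefore choose a finite extension $K'/K$ and a matrix $U\in M_n(A\otimes_{\Z_p}K')$ which is so close to $X_2P$ in $M_n(\bC_N)$ that Lemma~\ref{lem:perturb} applies to $T=X_2^{-1}UP^{-1}$. Since $A=\cO\oplus(s,t)$, we can take $U$ to be diagonal at the origin. We also take $K'$ to contain the Galois closure of $E$ over $\Q_p$.

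Let $\Phi'$ and $P'$ be given by the lemma, and put $Q=\Phi'P'$. Over $\bC[1/\xi]$ we have
\begin{equation}\label{eq:Q}
 Q=X_1\Delta U',\qquad U'\in\GL_n(\bC),\quad U'\equiv U\bmod\xi^{2h}.
\end{equation}
For $\gamma\in\Gal_{K'}$, put $C_\gamma=Q\gamma(Q)^{-1}\in\xi^{-2h}M_n(\bB_1)$. This is a cocycle. As $\varphi(Q)=P'b$, it satisfies
\begin{equation}\label{eq:C}
 \varphi(C_\gamma)=P'\gamma(P')^{-1},\qquad C_\gamma=\Phi'\varphi(C_\gamma)\gamma(\Phi')^{-1}.
\end{equation}

\begin{prop}\label{prop:integral}
After enlarging $K'$, the map $\gamma\mapsto C_\gamma$ is a continuous cocycle $\Gal_{K'}\to\GL_n(\bA)$, and $v_1(C_\gamma-1)\ge2h$ for all $\gamma$.
\end{prop}
\begin{proof}
We first show that $C_\gamma$ has no pole along $\xi$. The idempotents of $\widehat{\fS}$ map to idempotents of $E\otimes_{\Q_p}\BdR$, and these are fixed by $\Gal_{K'}$. Since $\gamma(f)/f$ is a unit, we have $\Delta\gamma(\Delta)^{-1}\in\GL_n(\bC)$. Since $\gamma(U)=U$, we have $U'\gamma(U')^{-1}\equiv1\bmod\xi^{2h}$, so the conjugate of this matrix by $\Delta$ lies in $M_n(\bC)$. By~\eqref{eq:Q}, the image of $C_\gamma$ lies in $M_n(\bC)$. Hence $C_\gamma\in M_n(\bB_1)$, by (P2).

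Put $\Xi_\gamma=\Phi'\gamma(\Phi')^{-1}-1\in\xi^{-2h}M_n(\bA)$. As $\gamma\to1$, both $v_1(\Xi_\gamma)$ and $v_1(C_\gamma-1)$ tend to infinity. In particular the cocycle is continuous. Enlarge $K'$ so that both quantities are always at least $2h$. By (P1), for every $q$ we have
\[
 v_q(\Xi_\gamma)\ge2h,\qquad v_q(\Phi'^{\pm1})\ge-h .
\]

We claim that, for every $q$, the matrix $C_\gamma-1$ is the image of some $Z_q\in M_n(\bB_q)$ with $v_q(Z_q)\ge2h$. This holds for $q=1$. Given $Z_q$, define $Z_{pq}\in\xi^{-2h}M_n(\bB_{pq})$ by
\[
 1+Z_{pq}=\bigl(1+\Phi'\varphi(Z_q)\Phi'^{-1}\bigr)(1+\Xi_\gamma).
\]
By~\eqref{eq:C}, the image of $Z_{pq}$ is $C_\gamma-1$. So $Z_{pq}\in M_n(\bB_{pq})$, by (P2). Furthermore
\[
 v_{pq}(Z_{pq})\ge\min(2hp-2h,\,2h)=2h.
\]
This proves the claim. Now (P3) shows that $C_\gamma\in M_n(\bA)$, and the cocycle relation shows that it is invertible.
\end{proof}

\subsection{The crystalline family}
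We can now finish the proof of Theorem~\ref{thm:local}.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
\emph{Construction of a representation over $A$.} Let $\bD_i$ be obtained from $(A/\fa^i)\otimes_{\Z_p}\Ainf$ by completing $[p^\flat]$-adically and inverting $[p^\flat]$. Thus $\bD_1=\F\otimes_{\F_p}C^\flat\langle s\rangle$, and $\varphi-1$ is surjective on $\bD_1$ with kernel $\F[s]=A/\fa$. Each $\fa^i/\fa^{i+1}$ is finite free over $A/\fa$, so $\bD_i^{\varphi=1}=A/\fa^i$ for all $i$.

As $\Phi'\equiv1\bmod\fa$, successive approximation gives $H\in\GL_n(\varprojlim_i\bD_i)$ with $H\equiv1\bmod\fa$ and $\Phi'\varphi(H)=H$. By~\eqref{eq:C}, the matrices
\[
 r_A(\gamma)=H^{-1}C_\gamma\gamma(H)
\]
are fixed by $\varphi$. They define a homomorphism $r_A:\Gal_{K'}\to\GL_n(A)$. It is $\fa$-adically continuous, because $A/\fa^i$ is discrete in $\bD_i$. It is trivial modulo $\fa$, because $v_1(C_\gamma-1)>0$.

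Modulo $\fa^i$, the entries of $r_A$ generate a finite local $\cO$-algebra with residue field $\F$. So $r_A$ is classified by a map $R^\square\to A$, where $R^\square$ is the lifting ring of the trivial representation of $\Gal_{K'}$.

\emph{Its points are crystalline and regular.} Let $x:A\to\cO_x$ be a specialisation to the ring of integers of a finite extension of $E$, with $t$ mapping into the maximal ideal. The matrix $\varphi(\Phi'_x)$ defines a Breuil--Kisin--Fargues module, and $\varphi(H_x)$ is a basis of its \'etale realisation. Put $\eta=[\epsilon]-1$, where $\epsilon$ is a compatible system of primitive $p$-power roots of unity. By \cite[Lem.~4.26]{BMS}, such a basis trivialises the module after inverting $\eta$; that is,
\[
 \varphi(H_x)\in\GL_n(\cO_x\otimes_{\Z_p}\Ainf[1/\eta]).
\]
Hence $J=\varphi(H_x)^{-1}P'_x$ lies in $\GL_n(\cO_x\otimes B_{\max})$. Applying $\varphi$ to the definition of $r_A$ and using~\eqref{eq:C}, we find that $r_x(\gamma)\gamma(J)=J$. So $r_x$ is crystalline, and the columns of $J$ are a basis of $D_{\mathrm{dR}}(r_x)$.

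Since $\varphi^{-1}(\eta)$ is a unit of $\BdR$, we have $H_x\in\GL_n(\cO_x\otimes\BdR)$. Also $J=H_x^{-1}Q_x$. By~\eqref{eq:Q}, the elementary divisors of $J$ in each factor of $\cO_x\otimes\BdR$ are those of $\Delta$. The labelled Hodge--Tate weights of $r_x$ are therefore given, up to sign, by the $\mu_{\tau,j}$. They are distinct and independent of $x$.

The kernels of the points $x$ have intersection zero, and $A$ is a domain. So $R^\square\to A$ factors through a single component of a crystalline lifting ring with regular weights. At the origin $\Phi'$ and the $C_\gamma$ are diagonal, so $r_A$ specialises there to a direct sum of characters. The component is thus diagonal.

\emph{Comparison with $r$.} Let $r'$ be the reduction of $r_A$ modulo $(\varpi,s-1)$, a representation over $\F[[t]]$. The reduction of $\Phi'$ is $B$. Let $\gamma\in\Gal_{K'K_\infty}$, and let $Z$ be the reduction of $C_\gamma-1$. Since $\gamma(B)=B$, equation~\eqref{eq:C} gives $Z=B\varphi(Z)B^{-1}$, and hence
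\[
 v^\flat(Z)\ge p\,v^\flat(Z)-2h .
\]
As $v^\flat(Z)\ge2h$ and $p>2$, this forces $Z=0$. By Lemma~\ref{lem:B}(2), the restrictions of $r$ and $r'$ to $\Gal_{K'K_\infty}$ are isomorphic. After conjugating $r_A$ by an element of $\GL_n(\cO[[t]])$, they are equal.

Both $r$ and $r'$ are semistable in the sense of Definition~\ref{defn:pst}. By Lemma~\ref{lem:B}(1), both are trivial on $\Gal_{K'}^\nu$ for some $\nu$. They therefore agree on $\Gal_{K'K_\infty}\cdot\Gal_{K'}^\nu$. This subgroup is open, because the Kummer tower $K'K_\infty/K'$ is arithmetically profinite in the sense of~\cite{Win}. Replacing $K'$ by its fixed field completes the proof.
\end{proof}

\section{Finiteness of global deformation rings}

\subsection{Polarized representations}
Let $M$ be an imaginary CM field with maximal totally real subfield $M^+$. Let $\cG_n$ be the group of \cite[\S2.1]{CHT}, with identity component $\GL_n\times\GL_1$ and multiplier character $\nu$. We consider homomorphisms $r$ from $\Gal_{M^+}$ to $\cG_n$ with $r^{-1}(\cG_n^\circ)=\Gal_M$, and we regard $r|_{\Gal_M}$ as an $n$-dimensional representation.

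\begin{prop}\label{prop:polarized}
Suppose that $p>2(n+1)$ and $\zeta_p\notin M$. Let $r:\Gal_{M^+}\to\cG_n(\F[[t]])$ be continuous and unramified almost everywhere. Assume that:
\begin{enumerate}
\item $\nu\circ r$ takes values in $\F^\times$ and is totally odd;
\item $\rbar|_{\Gal_{M(\zeta_p)}}$ is absolutely irreducible;
\item $r|_{\Gal_{M_w}}$ is potentially semistable for each $w|p$.
\end{enumerate}
Then $r$ has finite image.
\end{prop}

We recall three results of~\cite{BLGGT}. Keep the hypotheses on $p$, $M$ and $\rbar$; they imply that $\rbar(\Gal_{M(\zeta_p)})$ is adequate \cite[Prop.~2.1.2]{BLGGT}. Let $\mu$ be the Teichm\"uller lift of $\nu\circ\rbar$. Let $S$ be a finite set of places of $M^+$, all split in $M$, which contains the places above $p$ and those where $\rbar$ ramifies. Choose a place $\widetilde v$ of $M$ above each $v\in S$.
\begin{enumerate}
\item[(a)] \cite[Thm.~4.3.1]{BLGGT}. Suppose given local lifts $r_v$ at the places $\widetilde v$, which for $v|p$ are potentially diagonalizable with distinct labelled weights. Then $\rbar$ has a lift with multiplier $\mu$, unramified outside $S$, whose restriction at each $\widetilde v$ lies on a common component with $r_v$.
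\item[(b)] \cite[Thm.~4.5.1]{BLGGT}. Such a lift becomes automorphic, of level prime to $p$, over a CM extension of $M$. This extension may be taken linearly disjoint from any given finite extension.
\item[(c)] \cite[Thm.~2.3.2]{BLGGT}, a result of Thorne~\cite{Tho}. Suppose that a lift with multiplier $\mu$ is automorphic of level prime to $p$ and is unramified outside $S$. At each $\widetilde v$ choose a component containing it, of a crystalline lifting ring if $v|p$. Then the deformation ring with these local conditions, with multiplier $\mu$ and no ramification outside $S$, is finite over $\cO$.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{prop:polarized}]
We may replace $M^+$ by any finite totally real extension which is linearly disjoint from the field cut out by $\rbar$ and $\zeta_p$. Such an extension can be chosen with prescribed Galois completions at finitely many places \cite[Lem.~4.1.2]{CHT}. So we may assume that $r$ is unramified outside a set $S$ as above. By Theorem~\ref{thm:local}, we may also assume that $r|_{\Gal_{M_{\widetilde v}}}$ factors through a diagonal component $\cC_v$ for each $v|p$.

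For $v\in S$ not above $p$, the lifting ring at $\widetilde v$ is $\cO$-flat \cite[Thm.~2.5]{Sho}. So here too $r|_{\Gal_{M_{\widetilde v}}}$ factors through an $\cO$-flat component $\cC_v$.

For each $v\in S$, choose a $\Qpbar$-point $r_v$ of $\cC_v$ which lies on no other component. For $v|p$ it is potentially diagonalizable, by definition. By (a), there is a global lift $r_1$ whose local restrictions lie on the $\cC_v$. By (b), it becomes automorphic over a CM extension $M'$ over which our hypotheses still hold.

At each place of $M'$ above $\widetilde v$, restriction maps $\cC_v$ into a single component. This component contains the restrictions of both $r_1$ and $r$. By (c), the corresponding global deformation ring over $M'$ is finite over $\cO$. Its map to $\F[[t]]$ classifying $r|_{\Gal_{M'^+}}$ therefore has image $\F$. So $r$ has finite image.
\end{proof}

\begin{remark}\label{rem:unitary}
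Suppose that $\rbar$ and $S$ are as above. Polarized deformation rings are topologically generated by traces \cite[Lem.~2.1.12]{CHT}. Proposition~\ref{prop:polarized} therefore shows that they are finite over $\cO$ for any fixed multiplier and any potentially semistable components at $p$. In regular weight, with a totally odd de Rham multiplier, they have dimension at least one \cite[Prop.~1.5.1]{BLGGT}. So for $\cG_n$ one obtains lifts on arbitrary components assuming only the irreducibility of $\rbar|_{\Gal_{M(\zeta_p)}}$, rather than that of its adjoint.
\end{remark}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Assume Hypothesis~\ref{hyp}. For every global deformation problem $\cS$, the ring $R_{\cS}$ is finite over $\cO$. If $\delta(\cS)=0$, it has positive $\cO$-rank, and the set of lifts of $\rhobar$ of type $\cS$ is finite and non-empty.
\end{thm}
\begin{proof}
By Proposition~\ref{prop:lower}, we need only prove finiteness. If $R_{\cS}/\varpi$ is not finite, it has a one-dimensional quotient which is a domain. Normalising this quotient and enlarging $E$, we obtain a non-constant deformation
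\[
 \rho:\Gal_{F,\Sigma}\to G(\F[[t]])
\]
of type $\cS$. We will derive a contradiction.

Let $V_i=\fg_i\otimes_{\F}\F[[t]]$, with $\Gal_{F_1}$ acting through $\rho$. This action preserves the Killing form. At each place above $p$ it is potentially semistable, as it is a specialisation of the adjoint representation over some $\Rbar_v$. We first show that $V_i$ is constant.

Choose a place $y\nmid2p$ of $F_0$ which splits completely in $F_1$ and lies below no place of $\Sigma$. Choose a quadratic character $\chi$ of $\Gal_{F_1}$ which ramifies at exactly one place above $y$. Put
\[
 W=\Ind_{\Gal_{F_1}}^{\Gal_{F_0}}(V_i\otimes\chi).
\]
This representation is orthogonal, and its rank $n$ satisfies $p>2(n+1)$. It is potentially semistable at the places above $p$, since on an open subgroup of a decomposition group it is a direct sum of local restrictions of $V_i$.

There is an inertia element $\iota$ at $y$ which acts by $-1$ on the summand $V_i\otimes\chi$ of $W$, and trivially on its other translates. This element lies in $\Gal_{F_0(\zeta_p)}$. That group permutes the translates transitively, because $F_1\cap F_0(\zeta_p)=F_0$. So, over any extension of $\F$, a non-zero $\Gal_{F_0(\zeta_p)}$-submodule of $\overline W=W/tW$ is stable under the projections onto the translates, and meets each of them. By the irreducibility of $\fg_i$, it is everything. Thus $\overline W|_{\Gal_{F_0(\zeta_p)}}$ is absolutely irreducible.

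Choose a totally imaginary quadratic extension $M/F_0$ which is not contained in the field cut out by $\overline W$ and $\zeta_p$. Let $(\ ,\ )$ be the invariant form on $W$, and let $c$ be a complex conjugation. The pairing $(w,cw')$ is symmetric. By \cite[Lem.~2.1.1]{CHT}, it extends $W|_{\Gal_M}$ to a homomorphism $\Gal_{F_0}\to\cG_n(\F[[t]])$, whose multiplier is the quadratic character of $M/F_0$.

By Proposition~\ref{prop:polarized}, $W$ has finite image, so its traces lie in $\F$. A deformation of an absolutely irreducible representation is determined by its traces. Hence $W\cong\overline W\otimes_{\F}\F[[t]]$. Taking the $(-1)$-eigenspace of $\iota$ shows that $V_i$ is isomorphic to the constant deformation of $\fg_i$.

Now suppose that, after conjugation, $\rho\equiv\rhobar\bmod t^j$ for some $j\ge1$. Write $\rho\equiv(1+t^jz)\rhobar\bmod t^{j+1}$, where $z\in Z^1(\Gal_F,\fg)$. An isomorphism from $V_i$ to the constant deformation is scalar modulo $t^j$, by Schur's lemma. It follows that the class of $\ad z$ in $H^1(\Gal_{F_1},\End\fg_i)$ vanishes for each $i$.

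The equivariant map $\ad:\fg_i\to\End\fg_i$ is split injective, because the Killing form is non-degenerate. Also $p\nmid[F_1:F]$. So $z$ is a coboundary, and a further conjugation makes $\rho\equiv\rhobar\bmod t^{j+1}$. By induction the deformation $\rho$ is constant, which is the required contradiction.
\end{proof}

\section{Positive defect}

\subsection{Taylor--Wiles places}
In this section we assume Hypothesis~\ref{hyp}, and suppose that $\rhobar(\Gal_{F_1(\zeta_p)})$ contains a regular semisimple element of $G^\circ(\F)$. Let $l$ be the rank of $\Gder$. We combine Theorem~\ref{thm:main} with the dimension count of the Taylor--Wiles method, in which the defect appears as in~\cite{CG}.

A \emph{Taylor--Wiles place of level $p^N$} is a place $v\notin\Sigma$ which splits completely in $F_1(\zeta_{p^N})$, and for which $\rhobar(\operatorname{Frob}_v)$ is regular semisimple. Put $m=\dim H^1(\Gal_{F,\Sigma},\fg(1))$.

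\begin{lem}\label{lem:TW}
For each $N\ge1$ there is a set $Q_N$ of $m$ Taylor--Wiles places of level $p^N$ such that the map
\[
 H^1(\Gal_{F,\Sigma},\fg(1))\to\bigoplus_{v\in Q_N}H^1(\Gal_{F_v},\fg(1))
\]
is injective.
\end{lem}
\begin{proof}
It suffices to show that a given non-zero class $z$ is non-zero at infinitely many such places. Put $L_N=F_1(\zeta_{p^N})$. Let $\Gamma$ be the image of $\Gal_{L_N}$ in $\GL(\fg)$, and let $\Gal_{L'}$ be the kernel.

The group $\Gal_{L_N}$ is normal of $p$-power index in $\Gal_{L_1}$. So $\fg$ is a semisimple $\Gamma$-module, and $\fg^\Gamma=0$. In particular $\Gamma$ has no non-trivial normal $p$-subgroup. By \cite[Thm.~A]{Gur}, every faithful module of dimension at most $p-2$ for such a group is semisimple. Hence $H^1(\Gamma,\fg)=0$.

As $p\nmid[L_1:F]$, inflation--restriction now shows that $z|_{\Gal_{L'}}\ne0$. The span of $z(\Gal_{L'})$ is a non-zero $\Gal_{L_1}$-submodule of $\fg$, so it projects onto some $\fg_i$.

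A semisimple element has order prime to $p$, so there is a $\sigma\in\Gal_{L_N}$ with $\rhobar(\sigma)$ regular semisimple. Since $(\sigma-1)\fg_i\ne\fg_i$, we can choose $\tau\in\Gal_{L'}$ such that
\[
 z(\tau\sigma)=z(\tau)+z(\sigma)\notin(\sigma-1)\fg .
\]
The element $\rhobar(\tau)$ is central in $G^\circ$, so $\rhobar(\tau\sigma)$ is again regular semisimple. The Chebotarev density theorem, applied to $\tau\sigma$, gives the required places.
\end{proof}

Enlarging $E$ once and for all, we may assume that the connected centraliser of each regular semisimple element in the image of $\rhobar$ is split. For $v\in Q_N$, lift the connected centraliser of $\rhobar(\operatorname{Frob}_v)$ to a split maximal torus $T_v$ of $G^\circ$.

No root takes the value $1$ on $\rhobar(\operatorname{Frob}_v)$, and $\#k(v)\equiv1\bmod p$. The usual induction on the length of the coefficient ring therefore shows that every lifting of $\rhobar|_{\Gal_{F_v}}$ can be conjugated into $T_v$ by an element reducing to the identity. Inertia then acts by a well-defined homomorphism from the $p$-part of $k(v)^\times$ to $T_v\cap\Gder$.

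Let $R_N$ classify the deformations of $\rhobar$ to representations of $\Gal_{F,\Sigma\cup Q_N}$ which satisfy the conditions of $\cS$ at $\Sigma$, and for which these homomorphisms are killed by $p^N$. They make $R_N$ into an algebra over $\cO[\Delta_N]$, where $\Delta_N\cong(\Z/p^N)^{lm}$. The quotient of $R_N$ by the augmentation ideal is $R_{\cS}$.

A character $\chi:\Delta_N\to\Zpbar^\times$ determines an inertial type at each $v\in Q_N$, and this type is realised by a $T_v$-valued local lift. Imposing these types, which are constant on components, gives a global deformation problem $\cS_\chi$ extending $\cS$ over a finite extension of $E$.

\subsection{Most types have no lift}

\begin{thm}\label{thm:defect}
There is a constant $c_0$, independent of $N$, such that the proportion of the characters $\chi$ of $\Delta_N$ for which $\rhobar$ has a lift of type $\cS_\chi$ is at most $c_0\,p^{-\delta(\cS)N}$. Consequently, every problem extending $\cS$ admits a lift if and only if $\delta(\cS)=0$.
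\end{thm}
\begin{proof}
Put $j=|\Sigma|\dim\fg$. Adding framings at the places in $\Sigma$ replaces $R_N$ by the $R^{\loc}_{\cS}$-algebra $R_N[[y_1,\dots,y_j]]$. As in \cite[\S4.2]{BG}, its relative tangent space has dimension at most
\[
 g=\dim\ker\Bigl(H^1(\Gal_{F,\Sigma\cup Q_N},\fg)\to\bigoplus_{v\in\Sigma}H^1(\Gal_{F_v},\fg)\Bigr)+\sum_{v\in\Sigma}\dim\fg^{\Gal_{F_v}} .
\]
The dual Selmer group vanishes by Lemma~\ref{lem:TW}. At each $v\in Q_N$ we have $\dim H^1(\Gal_{F_v},\fg)-\dim H^0(\Gal_{F_v},\fg)=l$. The Greenberg--Wiles formula and~\eqref{eq:H0} thus give
\[
 g=lm-\sum_{v|\infty}\dim\fg^{\Gal_{F_v}} .
\]
So $(R_N/\varpi)[[y_1,\dots,y_j]]$ is a quotient of the ring
\[
 R_\infty=(R^{\loc}_{\cS}/\varpi)[[x_1,\dots,x_g]],
\]
which is independent of $N$. By~\eqref{eq:dimloc}, its dimension is $j+lm-\delta(\cS)$.

By Theorem~\ref{thm:main}, the $a$-th power of the maximal ideal of $R_{\cS}/\varpi$ vanishes for some $a$. The augmentation ideal of $\F[\Delta_N]$ is generated by $lm$ elements whose $p^N$-th powers vanish. It follows that the maximal ideal of
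\[
 (R_N/\varpi)[[y_1,\dots,y_j]]/(y_1^{p^N},\dots,y_j^{p^N})
\]
has vanishing $(alm+j)p^N$-th power. The Hilbert--Samuel function of $R_\infty$ now gives
\[
 p^{Nj}\dim_{\F}(R_N/\varpi)=O\bigl(p^{N(j+lm-\delta(\cS))}\bigr).
\]
Hence $R_N$ is finite over $\cO$, and has $O(|\Delta_N|\,p^{-\delta(\cS)N})$ points over $\Zpbar$.

A lift of type $\cS_\chi$ is such a point. It determines $\chi$ up to the action of the Weyl groups of the $m$ tori $T_v$, so it accounts for a bounded number of characters. This proves the first assertion.

If $\delta(\cS)>0$, then for large $N$ some $\cS_\chi$ has no lift. If $\delta(\cS)=0$, then every problem extending $\cS$ also has defect zero, and has a lift by Theorem~\ref{thm:main}.
\end{proof}

\end{document}
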